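\documentclass[12pt, a4paper]{article}
\usepackage{mathptmx} \usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, theorem}
\theoremstyle{break}
\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition} \newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theorembodyfont{\upshape}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\mybox}{\hspace*{\fill}\rule{2mm}{2mm}}
\newcommand{\K}{\mathcal{K}} \newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf{a}} \newcommand{\bh}{\mathbf{h}}
\newcommand{\bw}{\mathbf{w}} \newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}} \newcommand{\bD}{\mathbf{D}}
\newcommand{\bL}{\mathbf{L}}
\title{Biaccessing angles and infinite ray connections\\in quadratic matings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document} \maketitle

\begin{abstract}
\noindent In the mating of two quadratic polynomials, the biaccessing angles
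of both Julia sets combine to form ray connections. It is shown that these
connections can be infinite, although the Julia sets are locally connected and
the parameters are not in conjugate limbs of the Mandelbrot set. Then the glued
space is not Hausdorff, so the quadratic mating conjecture fails already at the
topological level. Examples are dense in terms of external angles. One
polynomial may be hyperbolic or the Chebyshev polynomial, or both polynomials
may be the same. Moreover, any two non-conjugate limbs contain hyperbolic pairs
with arbitrarily long periodic ray connections. For a generic pair, the angles
on connections of any given length have positive Hausdorff dimension.
\end{abstract}

\section{Introduction}
A locally connected Julia set of $f_c(z)=z^2+c$ is described by the pairs of
external rays that land together. The angles of these rays are called
biaccessing. Their Hausdorff dimension is the core entropy divided by $\log2$,
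see Jung \cite{jce}, and it is continuous in the parameter \cite{tio, ds}.
This theory deals with one polynomial at a time. The way in which the
biaccessing angles of \emph{two} polynomials meet decides whether their Julia
sets can be glued to a sphere:
\begin{itemize}
\item In the formal mating, each external ray runs from one Julia set to the
other one. At a pinching point we may change to another ray and run back.
Repeating this gives a \emph{ray connection}. The topological mating is
obtained by collapsing all ray connections, provided that the result is a
sphere.
\item For parameters in conjugate limbs of the Mandelbrot set $\M$, a cyclic
connection prevents this. For postcritically finite polynomials there is no
other obstruction, and the mating is even a rational map, by work of Rees,
Tan, and Shishikura \cite{rees, tan, shi}.
\end{itemize}
The quadratic mating conjecture predicts the same for all polynomials with
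locally connected Julia sets; see \cite[Conjecture~2.4]{jrc} for the statement
and \cite{mateq} for a survey of problems. It has been confirmed for
geometrically finite pairs \cite{ht}, for fixed Siegel disks of bounded type
\cite{yz}, and for non-renormalizable polynomials mated with the Basilica
\cite{ay}, among other cases.

The closest earlier work is concerned with the length of ray connections.
According to Epstein, the topological mating exists when all classes are trees
of bounded diameter \cite{pm}. Milnor \cite{m14}, Jung \cite{jrc}, and Sodr\'e
\cite{sod} obtain such bounds for various families by comparing the angles of
two Hubbard trees. See Loukidou \cite{lou} for finiteness in the Misiurewicz
case. Non-Hausdorff matings are constructed in \cite[Section~5]{jrc}, but these
come from conjugate limbs. For quadratic polynomials in non-conjugate limbs, I
am not aware of an earlier example with an infinite connection, or of a proof
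that the lengths are unbounded. Both are given here:
\begin{itemize}
\item \textbf{The topological mating need not exist.} For any two intervals of
angles in non-conjugate limbs, the first one contains a wake and the second one
contains the angle of a finitely renormalizable polynomial $Q$ with dendrite
Julia set, such that the following holds. For \emph{every} $P$ in the wake with
locally connected Julia set, the mating of $P$ and $Q$ has a ray-equivalence
class which is an infinite arc and is not closed. The same happens for
$P(z)=z^2-2$ and for self-matings (Theorem~\ref{Tinf}).
\item \textbf{There is no bound for hyperbolic pairs}, not even within two
given wakes. For generic pairs, the analogue of the biaccessibility dimension
for connections of length $n$ is positive for all $n$ (Theorem~\ref{Tlong}).
\end{itemize}

Known results are collected in \textbf{Section~\ref{2}}. In
\textbf{Section~\ref{3}}, ray connections are described by binary digits. The
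description is the same for all parameters in two intervals, as long as the
orbits of the angles avoid these intervals. This is the persistence of
biaccessing angles used for monotonicity in \cite[Section~4.3]{jce}.

The main step is made in \textbf{Section~\ref{4}}. It starts from a periodic
connection that is reversed after half of its period, and produces a longer one
with the same symmetry, for a smaller interval of parameters. The reason is
that two nearby connections with an even number of rays are displaced in
opposite directions at their two ends. So if one end is kept outside of a wake,
which makes the connection persistent, then the symmetry moves the other end
into the wake. There a new pair of rays can be attached. Closing up
heteroclinic orbits is a standard tool of hyperbolic dynamics, and the passage
to a limit of finite configurations is similar in spirit to the construction of
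wandering triangles by Blokh--Oversteegen \cite{bo}.

The induction is started with explicit words in \textbf{Section~\ref{5}}. The
theorems are proved in \textbf{Section~\ref{6}}, where we must check in
particular that the limiting polynomial has a locally connected Julia set.

\section{Background} \label{2}
This section fixes the notation and states the results to be quoted later.

\subsection{Quadratic dynamics} \label{2q}
The filled Julia set of $f_c$ is $\K_c$\,, and $\sigma$ denotes the doubling of
angles. If $\K_c$ is locally connected, every dynamic ray lands, and the
landing point depends continuously on the angle. We shall need the following:
\begin{itemize}
\item \textbf{Wakes} \cite{mer}. The rays at a periodic point with a rational
ray all have the same period. There are at most two of them, or they belong to
a single cycle. Suppose two periodic rays land together and bound a sector,
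which contains the critical value and no ray landing at that periodic orbit.
Then the parameter rays with these angles land at a root and bound a wake. For
all parameters in the wake, the two dynamic rays land together and bound a
sector containing the critical value. Every root has exactly two angles. Wakes
are nested or disjoint, and every interval of angles contains the angles of a
wake. We speak of the wake of an open interval $W$ of angles.
\item \textbf{Tuning} \cite{daa, mlcj}. A small Mandelbrot set $\M'$ of period
$m$ is connected. The angles of its root are $u_-^\infty$ and $u_+^\infty$ for
two binary words of length $m$. The angles of all roots in $\M'$ are
concatenations of $u_-$ and $u_+$\,. The period of any periodic concatenation
is a multiple of $m$.
\item \textbf{Yoccoz Theorem} \cite{hy3, mlcj}. If all cycles of $f_c$ are
repelling and $c\in\M$ belongs to finitely many small Mandelbrot sets only,
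then $\K_c$ is a locally connected dendrite, and the parameter rays
accumulating at $c$ land there.
\item \textbf{No wandering triangles} \cite{tgdr}. In a locally connected
quadratic Julia set, a point with three or more rays is periodic or
preperiodic with rational angles, or it is eventually mapped to the critical
value. Rational rays land together with rational rays only.
\end{itemize}
The itinerary of an angle with respect to $\theta$ records on which side of the
diameter from $\theta/2$ to $(\theta+1)/2$ its iterates are.

\begin{lem}[Itineraries and landing points, Bruin--Schleicher]\label{Lland}
Let $\K_c$ be locally connected. If the critical value is in the Julia set, let
$z_1=c$ and let $\theta$ be one of its angles. Otherwise let $\theta$ be a
characteristic angle, with landing point $z_1$\,. Consider two rays whose
landing points are never mapped to $z_1$\,. They have a common landing point
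precisely when their itineraries with respect to $\theta$ agree.
\end{lem}

See \cite[Lemma~4.1]{jce} for a proof.

\subsection{Matings and ray connections} \label{2m}
Suppose $\K_b$ and $\K_c$ are connected and locally connected. In the formal
mating of $f_b$ and $f_{\bar c}$\,, the two planes are joined along their
circles at infinity with opposite angles. By complex conjugation, we may think
of \emph{the ray} $\varphi$ as an arc between the landing points of the angle
$\varphi$ in $\K_b$ and in $\K_c$\,. The parameters $b$ and $\bar c$ are in
conjugate limbs if and only if $b$ and $c$ are in the same limb.

Rays and landing points form a graph, whose components are the non-trivial
ray-equivalence classes. A ray connection is an arc in this graph, and its
length is the number of its rays. The topological mating exists if the quotient
by ray-equivalence is a sphere. This is necessary for the existence of the
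geometric mating, which is a rational map conjugate to the induced dynamics.

\begin{thm}[Rees--Shishikura--Tan]\label{Trst}
If $f_b$ and $f_c$ are postcritically finite and belong to different limbs,
then the topological mating of $f_b$ and $f_{\bar c}$ exists. In particular,
all ray-equivalence classes are trees.
\end{thm}

See \cite{rees, tan, shi} and \cite[Theorem~2.3, Proposition~2.5]{jrc}. Note
that a class of periodic rays is finite, since all its rays have the same
period.

\section{Chains of angles} \label{3}
Throughout, $I_0$ and $J_0$ are open intervals of angles in the wakes of two
different limbs. A closed interval $I\subset I_0$ will be fixed for $b$. The
interval $J\subset J_0$ for $c$ will be made smaller repeatedly.

\subsection{Legal words} \label{3w}
Angles are non-dyadic numbers in $(0,1)$, identified with their binary
expansions. For a finite word $u$, the angle $ux$ is obtained by writing $u$ in
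front of $x$.

We consider tuples $X=(x_i)$ of angles, whose indices run from an even number
to an odd number. Call $(x_{2i},x_{2i+1})$ a \emph{$P$-pair} and
$(x_{2i-1},x_{2i})$ a \emph{$Q$-pair}. So every entry is in a $P$-pair, and all
entries except the first and the last one are in a $Q$-pair. The reversed tuple
is denoted by $X^*$; it has the same pairs.

A bold letter $\bw$ denotes a tuple of words with a common length $|\bw|$, and
is called a word again. It is written in front of $X$ entry by entry, and its
reversal $\bw^*$ is the same tuple of words in the opposite order. We use the
maximum norm for tuples, and we have
\begin{equation}\label{eqc}
\bw X-\bw Y=2^{-|\bw|}\,(X-Y)\ .
\end{equation}
In particular, $\bw$ preserves the signs of all entries of $X-Y$.

\begin{dfn}[Legal words and chains]\label{Dchain}
$1$. A word of length $1$ is \emph{legal at $X$ for $J$}, if the following
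holds for every $Q$-pair of $X$: both entries are outside of $J$, and the two
digits written in front of them are different exactly when $J$ lies between the
two entries. The same is required for every $P$-pair and the interval $I$.

$2$. A longer word is legal at $X$, if its digits can be written from right to
left in legal steps. Its \emph{margin} is the least distance of a $P$-pair
entry from $I$, or of a $Q$-pair entry from $J$, in the tuples where these
steps are taken.

$3$. $X$ is a \emph{chain for $J$}, if adjacent entries are different, the
entries of its $P$-pairs and $Q$-pairs are outside of $I$ and $J$,
respectively, and the steps from $\sigma^{k+1}X$ to $\sigma^kX$ are legal for
all $k\ge0$.
\end{dfn}

Equal entries are allowed in items~1 and~2. Legality is checked for each pair
separately. It is preserved by reversal and by passing to a subinterval of $J$.
From (\ref{eqc}) we obtain immediately:

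\begin{lem}[Perturbation]\label{Lpert}
If $\bw$ is legal at $X$ with margin $\delta$ and $|Y-X|<\delta$, then $\bw$ is
legal at $Y$ with margin at least $\delta-|Y-X|$.
\end{lem}

\subsection{Realization of chains} \label{3r}
Say that $c\in\M$ is \emph{subordinate} to $J$, if $\K_c$ is locally connected
and $c$ is in the wake of an interval whose closure is contained in $J$. There
are Misiurewicz parameters and hyperbolic parameters subordinate to any
interval.

\begin{lem}[Chains are ray connections]\label{Lreal}
Let $X$ be a chain for $J$, and let $b$ and $c$ be subordinate to $I$ and $J$.

$1$. The rays of each $P$-pair land together in $\K_b$\,, and those of each
$Q$-pair in $\K_c$\,.

$2$. The entries of $X$ are pairwise different. Omitting the first and the last
one gives a ray connection.

$3$. Suppose chains $X^j$ for $J$ converge to the periodic chain $X$, and their
first entries are larger than that of $X$. Then for large $j$, the signs of
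$X^j-X$ are $(+,-,+,\dots,-)$.

$4$. Suppose $X$ has at least six entries and $\sigma^kX=X^*$ for some $k\ge1$.
Then the third entry is not in the orbit of the first one.

$5$. Suppose $X$ is periodic and $J$ is the open interval between the entries
of one of its $Q$-pairs. Then $J$ is the interval of a wake.
\end{lem}

\textbf{Proof:} 1. The angle $\theta$ of Lemma~\ref{Lland} for $c$ belongs to
$J$. The orbit of any angle of $z_1$ meets $J$, while the orbits of the entries
of $Q$-pairs do not. So that lemma applies. Now $0x$ is in
$(\theta/2,(\theta+1)/2)$ if and only if $x>\theta$, and $1x$ is in this
interval if and only if $x<\theta$. Hence legality says that the two entries
have the same itinerary. The argument for $b$ is the same.

The itineraries do not change when $\theta$ is varied within $J$. So the
pattern of common landing points of these entries does not depend on the choice
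of $c$, nor on $b$. For the remaining items we may therefore take Misiurewicz
parameters, and Theorem~\ref{Trst} applies.

2. The rays of $X$ form a walk in a tree, without backtracking.

3. Only finitely many rays land at a periodic point. So if $x_i^j$ is close to
$x_i$ but different from it, the pairs $(x_i^j,x_{i+1}^j)$ and $(x_i,x_{i+1})$
have different landing points. Then these pairs are disjoint and do not
interlace. Since they are close, $x_{i+1}^j-x_{i+1}$ has the sign opposite to
$x_i^j-x_i$\,. Proceed along the chain.

4. The class of $X$ is a finite tree. Every iterate that maps it to itself is
an automorphism, so it fixes the center of the tree. One of these automorphisms
reverses the arc $X$, and thus the point of $X$ closest to the center is its
midpoint. The first and third rays are in the same half of $X$. So they have
different distances from the center, and no automorphism maps one to the other.

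5. The two rays land together and bound a sector containing the critical value.
Every ray landing at the same periodic orbit is an iterate of one of them, so
its angle is not in $J$. Apply the criterion of Section~\ref{2q}. \mybox

\section{Lengthening a symmetric chain} \label{4}
Two operations change the number of entries. For $X=(x_{-2},x_{-1},x_0,\dots)$
and $Y=(y_0,y_1,\dots)$ set
\[ \check X:=(x_0,x_1,\dots)\qquad\mbox{and}\qquad
   Y^+:=(y_1,y_0,\,y_0,y_1,y_2,\dots)\ . \]
So $Y^+$ has a new $Q$-pair with equal entries, and a new $P$-pair which
repeats the first one backwards. The same notation is used for words, and
$Y^{*+}$ means $(Y^*)^+$.

\begin{dfn}[Scheme of order $n$]\label{Dscheme}
A \emph{scheme of order} $n\ge0$ consists of an even number $p$, a tuple
$\Xi=(\xi_{-2},\dots,\xi_{2n+1})$, and a backward orbit $D_0=\Xi$,
$\sigma D_{k+1}=D_k$\,. With the notation
\[ W:=(\xi_0\,,\,\xi_{-1})\ ,\qquad \Theta:=\check\Xi\ ,\qquad
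   C_k:=(\check D_k)^*\ , \]
the following is required:

$($S$1)$ We have $\sigma^{p/2}\,\Xi=\Xi^*$ and $\xi_0<\xi_{-1}$\,, and $\Xi$ is
a chain for $W$.

$($S$2)$ The distance from $I$ to the orbits of all entries of $\Xi$ is larger
than the length $|W|$ and than $|\xi_{-2}-\xi_1|$.

$($S$3)$ All $D_k$ are chains for an interval $V=(\xi_0\,,\,\xi_0+\eta)\subset W$.

$($S$4)$ For some $q$ we have $C_{q+jp}\to\Theta$ as $j\to\infty$, and the
first entry of $C_{q+jp}$ is larger than $\xi_0$ for large $j$.

$($S$5)$ We have $D_k-(\check D_k)^+\to0$, and $(D_k)_0<(D_k)_{-1}$ for large
$k$.
\end{dfn}

Thus $C_k$ is a backward orbit that starts at $\Theta^*$ and approaches the
cycle of $\Theta$, with its first entry coming from inside of $W$. The reversed
orbit $\check D_k$ leads from $\Theta$ to $\Theta^*$. Along this orbit, the
additional $Q$-pair of $\Xi$ shrinks to a point and has the same orientation as
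in $\Xi$.

\begin{prop}[Inductive step]\label{Pstep}
Given a scheme of order $n$ and $\eps>0$, there is a scheme of order $n+1$,
denoted with primes, such that:

$1$. $\overline{W'}\subset W\cap(\xi_0\,,\,\xi_0+\eps)$.

$2$. $\Theta'$ is $\eps$-close to
$(\xi_0,\dots,\xi_{2n},\xi_{2n+1},\,\xi_{2n+1},\xi_{2n})$.

$3$. $\xi_0'$ begins with the first $q$ digits of the first entry of $C_q$\,,
where $q$ may be taken arbitrarily large. For large $k$, the first $k$ digits
of the first entry of $C_k'$ contain a subword of period $p$ and length $3pp'$.

$4$. There is a family of chains $(x_0,\dots,x_{2n+1})$ for $W'$, whose entries
$x_1$ form a set of positive Hausdorff dimension.
\end{prop}

\textbf{Proof:} \emph{Step 1: choice of constants.} Let $\bA$ be the word of
length $p$ with $\Xi=\bA\Xi$, and set $\ba=\check\bA$. If two backward orbits
approach each other, their new digits agree eventually. So after increasing $q$
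by a multiple of $p$, (S4) and (S5) give
\begin{equation}\label{eqtail}
C_{q+jp}=\ba^jC_q \qquad\mbox{and}\qquad D_{q+jp}=(\ba^{*+})^jD_q
\qquad\mbox{for } j\ge0\ .
\end{equation}
Write $C_q=\bh\Theta^*$ and $D_q=\bD\Xi$ with words of length $q$. Then
$\check\bD=\bh^*$. Denote the first entry of $C_q$ by $z$. For large $q$ we
have in addition:
\begin{itemize}
\item $|C_q-\Theta|<\eps/2$, $|D_q-\Theta^{*+}|<\eps/2$, and
$(D_q)_0<(D_q)_{-1}$\,.
\item $z\in V$, and the signs of $C_q-\Theta$ alternate by
Lemma~\ref{Lreal}.3. In particular $(C_q)_{2n+1}<\xi_{2n+1}$\,.
\item (S2) remains true with $(C_q)_1$ in place of $\xi_1$\,.
\item $z$ is not periodic. For $\sigma^qz=\xi_{2n+1}$ is fixed by $\sigma^p$,
but $z$ is closer to $\xi_0$ than any other fixed point of $\sigma^p$ is.
\end{itemize}
Choose a closed interval $J\subset V\cap(\xi_0\,,\,\xi_0+\eps)$ with $z$ in its
interior, which contains none of the finitely many angles $\sigma^jz$, $j\ge1$.

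The entries of the tuples $D_k$ avoid $I$ and accumulate only at iterates of
the entries of $\Xi$. The entries of their $Q$-pairs avoid $V$. So there is a
$\delta>0$, such that the entire backward orbits $D_k$ and $C_k$ are legal for
$J$ with margin at least $\delta$. Moreover, $\bh^+$ is legal at $\Theta^{*+}$
for $J$: the new $Q$-pair consists of two equal angles $\sigma^jz\notin J$ and
receives equal digits, and the new $P$-pair is a copy of an old one. Decrease
$\delta$ so that it is a lower bound for this margin as well.

\emph{Step 2: two kinds of legal words.} We claim that there are
$\rho,\kappa>0$ with the following properties.

\textbf{(a)} Suppose $|Y-C_q^+|<\rho$ and $Y_0<Y_{-1}$\,. Then
$[Y_0\,,\,Y_{-1}]\subset J$, and all powers of $\bA$ are legal at $Y$ for the
interval $(Y_0\,,\,Y_{-1})$. All entries keep a distance of at least $\kappa$
from $I$.

\textbf{(b)} Suppose $|X-\Xi|<\rho$ and $N$ is large. Then
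\[ \bw:=\bh^+\,(\ba^{*+})^N\,\bD \]
is legal at $X$ for $J$ with margin at least $\kappa$. We have
$|\bw X-C_q^+|\le2^{-Np}$ and $(\bw X)_0<(\bw X)_{-1}$\,.

In (a), the pairs of $\check Y$ follow the orbit $C_{q+k}$\,, so they are
covered by (\ref{eqtail}) and Lemma~\ref{Lpert}. The $P$-pair
$(Y_{-2},Y_{-1})$ is close to $((C_q)_1\,,\,z)$. By (S2) its distance from
$(\xi_{-2},\xi_{-1})$ is smaller than the distance of the cycle of $\Xi$ from
$I$, so Lemma~\ref{Lpert} applies to this pair too.

It remains to consider the $Q$-pair $(Y_{-1},Y_0)$. Let $u$ consist of the last
$k\ge1$ digits of a power of the word $\bA_0$\,. Then $u\xi_0$ is in the cycle
of $\xi_0$\,, hence not in $W$. We show that $uY_0$ lies on the same side of
$(Y_0\,,\,Y_{-1})$ as $u\xi_0$\,. Since $uY_0>u\xi_0$\,, this is clear when
$u\xi_0\ge\xi_{-1}$\,. So let $u\xi_0\le\xi_0$ and assume $uY_0>Y_0$\,. Then
$\xi_0\in[u\xi_0\,,\,uY_0)$, which gives $\sigma^k\xi_0\in[\xi_0\,,\,Y_0)$. As
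the cycle avoids $W$, we get $\sigma^k\xi_0=\xi_0$ and $u\xi_0=\xi_0$\,. But
then $uY_0<Y_0$ by (\ref{eqc}), a contradiction. The argument for $Y_{-1}$ and
$\xi_{-1}$ is symmetric. So in each step the interval lies between the two
entries if and only if $W$ lies between the corresponding entries in the cycle
of $\Xi$. This proves (a).

In (b), the word $(\ba^{*+})^N\bD$ is legal at $X$ by (\ref{eqtail}) and
Lemma~\ref{Lpert}. The resulting tuple is within $2^{-Np}$ of $\Theta^{*+}$, so
$\bh^+$ is legal there and leads to a tuple within $2^{-Np}$ of $C_q^+$\,. For
small $\rho$ we have $(\bD X)_0<(\bD X)_{-1}$\,, and from then on these two
entries receive equal digits. This proves (b). The constants $\rho$ and
$\kappa$ do not depend on $N$.

\emph{Step 3: the new periodic chain.} Set $\bL:=\bw\bA^N$ and
$p':=|\bL|=2(q+Np)$. Let $\Lambda$ be the periodic tuple with
$\Lambda=\bL\Lambda$. Since $\bA^N\Lambda$ is within $2^{-Np}$ of $\Xi$, claim
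(b) applies to it for large $N$. So $\Lambda$ is within $2^{-Np}$ of $C_q^+$
and $\Lambda_0<\Lambda_{-1}$\,. Now (a) and (b) show that $\Lambda$ is a chain
for
\[ W':=(\Lambda_0\,,\,\Lambda_{-1})\ ,\qquad \overline{W'}\subset J\ . \]
The word $\check\bL=\bh\,(\ba^*)^N\,\bh^*\,\ba^N$ consists of two halves, which
are the reversals of each other. Hence
\[ \Lambda^\sharp:=\sigma^{p'/2}\Lambda=\bD\bA^N\Lambda
   \qquad\mbox{satisfies}\qquad
   \check\Lambda^\sharp=(\check\Lambda)^*\ . \]
So the first two entries of $\Lambda^\sharp$ can be attached at the other end
of $\Lambda$. Define
\[ \Xi':=(\Lambda_{-2},\dots,\Lambda_{2n+1},\,
   \Lambda^\sharp_{-1},\Lambda^\sharp_{-2})\ ,
   \qquad\mbox{thus}\qquad \Theta'=(\Lambda^\sharp)^*\ . \]
This tuple satisfies (S1). Its orbit keeps the distance $\kappa$ from $I$,
while $|W'|$ and $|\Lambda_{-2}-\Lambda_1|$ tend to $0$ as $N\to\infty$. This
gives (S2). Item~1 holds by the choice of $J$, and item~2 follows from
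$\check\Lambda\to C_q$ and $\Lambda^\sharp\to D_q$\,. Fix $N$ so large that all
of this is true, and that
\begin{equation}\label{eqsign}
\xi_0<\Lambda_0\ ,\qquad \xi_{-1}>\Lambda_{-1}\ ,\qquad
\xi_{2n+1}>\Lambda_{2n+1}\ .
\end{equation}
We shall also assume that $2^{-Np}$ is small compared to $\delta$ and to
$|(C_q)_1-(C_{q+p})_1|>0$.

\emph{Step 4: a backward orbit from $\Theta'$ to $\Theta'^*$.} Let $\bB$ be the
word of length $p/2$ with $\Xi=\bB\Xi^*$, so $\bA^*=\bB^*\bB$. For a large
number $L$, define a backward orbit $E_k$ of $E_0=\Theta'$ as follows. It runs
along the cycle of $\Theta'$ for $p'/2$ steps to $\Lambda^*$, and then through
\[ X:=\bB\,(\bA^*)^L\,\Lambda^*\ ,\qquad \bw X\ ,\qquad \bL\bw X\ ,\qquad
   \bL^2\bw X\ ,\qquad\dots \]
From $X$ on, the entries are indexed like those of $\Xi$. The steps from
$\Lambda^*$ to $X$ are legal for $W'$ by the reversed version of (a), and
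$X\to\Xi$ as $L\to\infty$.

By (\ref{eqc}), the inequalities (\ref{eqsign}) between $\Xi$ and $\Lambda$
hold between $\Xi=\bA^N\Xi$ and $\bA^N\Lambda$ as well. For large $L$ they hold
between $X$ and $\bA^N\Lambda$, and so they hold between $\bL^j\bw X$ and
$\bL^j\bw\bA^N\Lambda=\Lambda$ for all $j\ge0$.

The first two inequalities say that $W'$ lies between the entries $0$ and $-1$
of $\bL^j\bw X$. So we may apply (b) and (a) in turn, and all $E_k$ are chains
for $W'$. The third inequality says that the last entry of $\bL^j\bw X$
converges to that of $\Lambda$ from above. After $p'/2$ further backward steps,
the tuples converge to $\Lambda^\sharp=\Theta'^*$, and their last entries
converge to $\Lambda_0=\xi_0'$ from above. Hence $C_k':=E_k^*$ satisfies (S4).

\emph{Step 5: the additional pairs.} We extend $E_k$ to a backward orbit $D_k'$
of $\Xi'$ with $\check D_k'=E_k$\,. For $k\le p'/2$ use the cycle of $\Xi'$.
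After that, whenever digits $\mathbf{e}$ are written in front of $E_k$\,, write
$\mathbf{e}^+$ in front of $D_k'$\,. The first $2n+4$ entries of
$D'_{p'/2}=\Xi'^*$ form $\Lambda^\sharp$, and
$\Lambda^\sharp_0<\Lambda^\sharp_{-1}$\,. So (S5) follows from (\ref{eqc}). For
(S3) we must check legality for the first $P$-pair and the first $Q$-pair of
$D_k'$\,.

While $E_k$ runs from $\Lambda^*$ to $X$, the first $2n+4$ entries of $D_k'$
receive the digits of powers of $\ba^{*+}$, because the first $2n+2$ entries of
$\bA^*$ form $\ba^*$. They start at $\Lambda^\sharp$, which is close to
$D_q$\,. So these steps are legal for $J$ by (\ref{eqtail}) and
Lemma~\ref{Lpert}. When $E_k=X$, the tuple $D_k'$ is within $2^{-Lp}$ of
$\Xi^+$.

From then on, the first $P$-pair of $D_k'$ stays within $2\cdot2^{-Lp}$ of the
reversed first $P$-pair of $E_k$\,, and it receives the same digits. That pair
keeps the distance $\kappa$ from $I$, so these steps are legal for large $L$.

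Finally, consider the backward orbit through
$\Xi,\ \bw\Xi,\ \bL\bw\Xi,\ \dots$\,, including all intermediate steps, and let
$Z$ be the closure of the set of its first entries. This set does not depend on
$L$. It consists of preimages of $\xi_{-2}$ and of the cycle of
$\Lambda_{-2}$\,. The periodic angle $\xi_0'=\Lambda_0$ is not in the latter
cycle by Lemma~\ref{Lreal}.4, applied to $\Xi'$. It is not a preimage of
$\xi_{-2}$ either: it lies in $J$, and the cycle of $\xi_{-2}$ is the cycle of
$\xi_{2n+1}=\sigma^qz$, which avoids $J$. So $\xi_0'\notin Z$. Choose
$\eta'<|W'|$ such that $\xi_0'$ has a distance larger than $2\eta'$ from $Z$.
For large $L$, both entries of the first $Q$-pair of $D_k'$ stay within $\eta'$
of a common point of $Z$. So they lie on the same side of
$V':=(\xi_0'\,,\,\xi_0'+\eta')$, and their equal digits are legal. This proves
(S3).

\emph{Step 6: the remaining items.} Item~3 holds since $\check\bL$ begins with
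$\bh$, and since $E_k$ contains the word $(\bA^*)^L$; take $L\ge3p'$.

For item~4, consider all infinite concatenations of the two words
$\check\bL\ba$ and $\ba\check\bL$. Each of these tuples is within $2^{-Np}$ of
$C_q$ or of $C_{q+p}$\,. At such a tuple, all powers of $\ba$ are legal for $J$
by Lemma~\ref{Lpert}. They bring it close to $\Theta$, where $\check\bw$ is
legal by (b). So these tuples are chains for $J\supset W'$. The two words have
the same length $p+p'$, and their entries with index $1$ are different by the
last assumption in Step~3. Hence the entries $x_1$ form a self-similar Cantor
set of dimension $1/(p+p')$. \mybox

\section{Starting the induction} \label{5}
Schemes of order $0$ are constructed from a few explicit words. Choose words
$u$ and $v$, such that all angles beginning with $u$ are in $I_0$ and all
angles beginning with $v$ are in $J_0$\,. Choose different numbers
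$i_S,\,i_T>|u|+|v|+2$ and set
\[ S:=u\,1\,0^{i_S}1\ ,\qquad T:=v\,1\,0^{i_T}1\ ,\qquad
   m_0:=0\,1^\ell\ ,\qquad m_1:=1\,0^\ell\ ,\qquad m_\circ:=0\,1^{2\ell} \]
with $\ell>|S|+|T|$. In a concatenation of these five words, $S$ and $T$ occur
only where they have been written, since they are recognized by maximal runs of
$i_S$ or $i_T$ zeros. For $R=S$ or $R=T$, we have
\begin{equation}\label{eqord}
m_0R\dots\;<\;m_\circ\dots\;<\;m_1\dots
\end{equation}
for arbitrary continuations. A \emph{switch} of two sequences is a place where
one of them has $m_0$ and the other one has $m_1$\,.

\begin{lem}[Pairs with switches]\label{Lswitch}
Let $R=S$ or $R=T$, and let $H$ be an interval of angles beginning with $R$.
Suppose $x$ and $y$ agree except for infinitely many switches, each of which is
followed by $R$. At every occurrence of $R$ in $x$ or $y$, assume that the two
tails starting there are outside of $H$, and that $H$ lies between them exactly
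when a switch precedes immediately. Then all steps in the orbit of the pair
$(x,y)$ are legal with respect to $H$.
\end{lem}

\textbf{Proof:} At a switch, all $\ell+1$ digits are different. The tails after
the last of these digits surround $H$ by assumption. The tails after the other
ones are $1^iR\dots$ and $0^iR\dots$ with $i\ge1$. They surround $H$ because
$R$ contains both digits.

All other tails have the form $w\,m_0\dots$ and $w\,m_1\dots$ with a common,
possibly empty word $w$. Since $m_0$ and $m_1$ are consecutive binary numbers,
every angle in the closed interval between these tails begins with $wm_0$ or
$wm_1$\,. If $H$ meets this interval, then $R$ is an initial part of one of
these two words. So the assumption applies. \mybox

\begin{prop}[Initial schemes]\label{Pinit}
$1$. There are a closed interval $I\subset I_0$ and a scheme of order $0$ with
$W\subset J_0$\,.

$2$. If $I_0$ contains $1/2$, then $I$ may be chosen as a neighborhood of
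$1/2$.
\end{prop}

\textbf{Proof:} 1. Set $U_0:=S\,m_\circ m_0T$ and $U_1:=S\,m_\circ m_1T$, and
define the four blocks
\[ F_1:=S\ ,\qquad F_2:=U_0\ ,\qquad F_3:=U_0m_\circ\ ,\qquad
   F_4:=U_0m_\circ m_0U_1\ . \]
Let $I$ be a closed interval of angles beginning with $F_4m_\circ$\,. Call a
pair \emph{good}, if it is a tail of a pair made from a common sequence of
blocks, with a switch of either direction after each block, and such that $F_3$
is always followed by $F_2$\,.

Good pairs are legal with respect to $I$ by Lemma~\ref{Lswitch}. Indeed, at the
beginning of a block $F$ the two tails are $Fm_0S\dots$ and $Fm_1S\dots$\,. For
$F=F_1,\,F_2,\,F_4$ the angles in $I$ begin with $Fm_\circ$\,, so they lie
between the tails by (\ref{eqord}). For $F=F_3$ this follows from $U_0<U_1$\,.
The only other occurrence of $S$ is inside of $F_4$\,. There both tails begin
with $U_1$\,, so they are above $I$. The entries of good pairs form a compact
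set, which has a distance $\delta_0>0$ from $I$.

Set $G:=U_0m_\circ m_0S\,m_\circ$\,, so that $Gm_0T=F_3m_0F_2$ and
$Gm_1T=F_4$\,. For a large number $r$ define
\[ w:=T\,m_0\,(Sm_0)^r\,G\ ,\qquad \xi_0:=(w\,m_0\,w\,m_1)^\infty\ ,\qquad
   \xi_{-1}:=(w\,m_1\,w\,m_0)^\infty\ , \]
and $p:=2|wm_0|$. The angle $\xi_0$ may be written as
\[ \xi_0=T\,m_0\,\Big((F_1m_0)^r\,F_3m_0\,F_2m_0\,(F_1m_0)^r\,F_4m_0
   \Big)^\infty\ , \]
where the initial $T$ is the end of a block $F_4$\,. Replace all words $m_0$
displayed in this formula with $m_1$ to define $\xi_1$\,, and set
$\xi_{-2}:=\sigma^{p/2}\xi_1$\,. Then $(\xi_0,\xi_1)$ and $(\xi_{-2},\xi_{-1})$
are good pairs, and $\sigma^{p/2}\,\Xi=\Xi^*$.

The angles in $W=(\xi_0\,,\,\xi_{-1})$ begin with $Tm_0S$. In the $Q$-pair of
$\Xi$, the word $T$ occurs at the beginning of each $w$. There it follows a
switch, and the tails are the two endpoints of $W$. It also occurs within $G$,
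where both tails begin with $Tm_\circ$ and are above $W$. So
Lemma~\ref{Lswitch} gives (S1). Both $|W|$ and $|\xi_{-2}-\xi_1|$ are at most
$2^{-r}$, which gives (S2) when $2^{-r}<\delta_0$\,.

The backward orbit $D_k$ follows the cycle of $\Xi$ up to
$\sigma^{|Tm_0|}\,\Xi$. Then write $Tm_1$ in front of the entries $-1,\,0$ and
$Tm_0$ in front of the entries $-2,\,1$. The result is $D_p$\,. After that,
write the period word of $\xi_1$ repeatedly in front of the entries $-1,\,0$,
and that of $\xi_0$ in front of the entries $-2,\,1$.

All $P$-pairs obtained in this way are good. In the common digits written in
front of the $Q$-pair, $T$ is always followed by $m_1$ or $m_\circ$\,, so the
tails there are above $W$. Thus (S3) holds with $V=W$. The first entry of
$C_{p+jp}$ is
\[ (w\,m_0\,w\,m_1)^j\,T\,m_0\,S\,m_1\dots\;>\;\xi_0\ , \]
which gives (S4). For $k\ge p$, the first switch of the $Q$-pair has $m_0$ in
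the entry $0$ and $m_1$ in the entry $-1$. Together with (\ref{eqc}), this
gives (S5).

2. Now set $w:=T\,(01)^r$, define $\xi_0$\,, $\xi_{-1}$\,, and $p$ by the same
formulas, and let $\xi_1:=1-\xi_0$ and $\xi_{-2}:=1-\xi_{-1}$\,. Denote the
word complementary to $w$ by $\bar w$, and note that $\bar m_0=m_1$\,. The
entries $-1$ and $0$ of $D_{p+jp}$ are defined as
\[ (\bar w\,m_1\,\bar w\,m_0)^j\,\bar w\,m_1\,\xi_0
   \qquad\mbox{and}\qquad
   (\bar w\,m_1\,\bar w\,m_0)^j\,\bar w\,m_0\,\xi_{-1}\ , \]
respectively. The entries $-2$ and $1$ are their complements.

In all of these angles, the runs of equal digits are bounded independently of
$r$. So there is a closed neighborhood $I$ of $1/2$, from which they have a
distance of at least some $\delta_0>0$ independent of $r$. The $P$-pairs have
the form $(x,1-x)$, so they surround $I$ and have different digits in every
step. Thus they are legal, and (S2) holds for large $r$.

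The word $T$ occurs in the $Q$-pairs only at the beginning of a $w$. There it
follows a switch, and the tails are the endpoints of $W$. So
Lemma~\ref{Lswitch} gives (S1) and (S3) with $V=W$. The first entry of
$C_{p+jp}$ is $(wm_0wm_1)^j\,wm_1\dots>\xi_0$\,, which gives (S4). Finally,
(S5) is read off from the displayed angles. \mybox

\section{Long and infinite ray connections} \label{6}
Propositions~\ref{Pinit} and~\ref{Pstep} provide schemes of all orders $n$.
Their data are denoted by $\Xi_n$\,, $\Theta_n$\,, $p_n$\,, and $W_n$\,, and
the lower endpoint of $W_n$ by $e_n$\,. By Lemma~\ref{Lreal}.5, $W_n$ is the
interval of a wake, whose root will be called $r_n$\,.

\subsection{Finite connections} \label{6f}
Let $B_n(b,c)$ be the Hausdorff dimension of the set of angles, which belong to
a ray connection of length at least $n$ in the mating of $f_b$ and
$f_{\bar c}$\,. So $B_2(b,c)$ is the larger one of the two biaccessibility
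dimensions.

\begin{thm}[Arbitrarily long ray connections]\label{Tlong}
$1$. Let $I_0$ and $J_0$ be open intervals of angles in two different limbs.
For every $n$ there are two wakes with angles in $I_0$ and $J_0$\,, such that
for all $b$ and $c$ in these wakes with connected and locally connected Julia
sets, the mating of $f_b$ and $f_{\bar c}$ has a periodic ray connection of
length at least $n$, and $B_n(b,c)>0$. This applies to hyperbolic and to
Misiurewicz parameters in particular.

$2$. Among the pairs of angles in different limbs, there is a residual set with
the following property. The parameter rays land at parameters $b$ and $c$ with
locally connected Julia sets, there are periodic ray connections of unbounded
length, and $B_n(b,c)>0$ for all $n$.
\end{thm}

\textbf{Proof:} 1. Take wakes whose closed intervals are contained in $I$ and
in $W_{n+1}$\,. Apply Lemma~\ref{Lreal}.2 to $\Xi_n$ and to the chains from
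Proposition~\ref{Pstep}.4.

2. For each $n$, item~1 provides an open and dense set of pairs of angles. To
apply the Yoccoz Theorem, exclude the rational angles, the angles outside of
all limbs, and the tuned angles of each small Mandelbrot set. These form a
countable union of closed nowhere dense sets. \mybox

\subsection{Non-Hausdorff matings} \label{6i}

\begin{thm}[Failure of the topological mating]\label{Tinf}
Let $I_0$ and $J_0$ be open intervals of angles in two different limbs. There
are a wake $\mathcal{V}$ with angles in $I_0$ and uncountably many parameters
$c\in\M$, such that:

$1$. $f_c$ is at most finitely renormalizable, all of its cycles are repelling,
and $\K_c$ is a locally connected dendrite. The critical value has a single
external angle $t$, which is in $J_0$\,.

$2$. Let $b\in\mathcal{V}\cap\M$ have a locally connected Julia set. In the
formal mating of $f_b$ and $f_{\bar c}$\,, the ray-equivalence class of the ray
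$t$ is an infinite arc, and it is not closed. So the quotient space is not
Hausdorff, and neither the topological nor the geometric mating exists,
although $b$ and $\bar c$ are not in conjugate limbs.

$3$. If $I_0$ contains $1/2$, we may assume that $-2\in\mathcal{V}$. Then the
mating of $f_c$ with itself has an infinite class that is not closed as well.
\end{thm}

\textbf{Proof:} Let $\mathcal{V}$ be a wake whose closed interval of angles is
contained in $I$. In the situation of item~3, use Proposition~\ref{Pinit}.2 and
a wake around $-2$.

Denote by $d_n$ the least distance between two entries of $\Theta_n$\,; it is
positive by Lemma~\ref{Lreal}.2. In the step from $n$ to $n+1$, apply
Proposition~\ref{Pstep} with
\begin{equation}\label{eqeps}
\eps_n<4^{-p_n}\qquad\mbox{and}\qquad
\eps_n<\tfrac1{10}\,2^{k-n}\,d_k\quad\mbox{for all } k\le n\ .
\end{equation}
By item~3 of that proposition we may arrange that for $n\ge1$, the expansion of
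$e_{n+1}$ contains a subword of period $p_{n-1}$ and length $3p_{n-1}p_n$\,.
The intervals $\overline{W_n}$ are nested and shrink to an angle $t$. In every
step we can obtain two disjoint intervals $\overline{W_{n+1}}$\,, by repeating
the step with a smaller $\eps_n$\,. So there are uncountably many possible
limits $t$, and we keep only the irrational ones. By compactness, there is a
parameter $c\in\M$ in the wakes of all $W_n$\,.

1. If $c$ was in the closure of a hyperbolic component, that component would be
contained in all of these wakes. This is impossible because $|W_n|\to0$. So all
cycles of $f_c$ are repelling.

Suppose $c$ belongs to a small Mandelbrot set $\M'$ of period $m$. We show that
$m\le p_0$\,. For large $n$, the connected set $\M'$ meets the wake of $W_n$
but is not contained in its closure, so $r_n\in\M'$. It suffices to prove
\[ r_n\,,\;r_{n+1}\in\M' \quad\Longrightarrow\quad r_{n-1}\in\M'
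   \qquad\mbox{for } n\ge1\ , \]
because then $r_0\in\M'$, and $m$ divides the period of $e_0$\,.

Now $r_n\in\M'$ gives $m\le p_n$\,, and $r_{n+1}\in\M'$ shows that $e_{n+1}$ is
a concatenation of the tuning words $u_\pm$\,. So its subword of period
$p_{n-1}$ contains $p_{n-1}$ consecutive tuning words. Repeating these gives a
periodic concatenation whose period divides $p_{n-1}$\,. Hence $m\le p_{n-1}$\,.

The interval $W^\circ=(u_-^\infty,\,u_+^\infty)$ contains $W_n$\,, so it is
nested with $W_{n-1}$\,. If it was strictly smaller than $W_{n-1}$\,, we would
have $e_{n-1}<u_-^\infty\le e_n$\,. But different angles of periods at most
$p_{n-1}$ have a distance larger than $4^{-p_{n-1}}$, contradicting
(\ref{eqeps}). So $W^\circ\supset W_{n-1}$\,. Then $r_{n-1}$ is the root of
$\M'$, or it separates that root from $r_n$\,. In both cases $r_{n-1}\in\M'$.

Thus $c$ is in finitely many small Mandelbrot sets only, and the Yoccoz Theorem
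applies. Every angle of the critical value belongs to all $W_n$\,, so it is $t$.

2. By Proposition~\ref{Pstep}.2 and (\ref{eqeps}), the entry of $\Theta_n$ with
index $j$ converges to an angle $x_j$ as $n\to\infty$, and $x_0=t$. More
precisely, for every $n$:
\begin{itemize}
\item For $j\le2n+1$, the angle $x_j$ is within $d_n/5$ of the entry $j$ of
$\Theta_n$\,.
\item For $j\ge2n$, the angle $x_j$ is within $d_n/5$ of one of the last two
entries of $\Theta_n$\,.
\end{itemize}
So the angles $x_j$ are pairwise different, and no accumulation point of this
sequence is one of its members.

The parameter $b$ is subordinate to $I$, and $c$ is subordinate to every
$W_n$\,. By Lemma~\ref{Lreal}.1 and the continuity of landing points, the rays
$x_{2i}$ and $x_{2i+1}$ land together in $\K_b$\,, and the rays $x_{2i+1}$ and
$x_{2i+2}$ land together in $\K_c$\,. Since $t$ is irrational, all $x_j$ are
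irrational.

No further rays land at these points. In $\K_c$\,, the critical value has one
ray, and the critical point and its preimages have two rays each. In $\K_b$\,,
the landing point of $x_j$ is never mapped to the critical value: the angles of
the critical value are in the interior of $I$, while all iterates of $x_j$ are
limits of angles outside of $I$. So in both Julia sets a third ray would give a
wandering triangle.

Hence the class of the ray $t$ consists precisely of the rays
$x_0,\,x_1,\,x_2,\,\dots$ and their landing points, which form an infinite arc.
It accumulates at a ray that does not belong to it. So its image in the
quotient space is a point that is not closed.

3. Taking $b=-2$ in item~2 shows $x_{2i+1}=-x_{2i}$ modulo $1$. In the mating
of $f_c$ with itself, the ray $\varphi$ of the first copy continues as the ray
$-\varphi$ of the second copy. So the ray $x_1$ of the first copy ends at the
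critical value of the second copy. In the first copy it lands together with
$x_2$\,, which continues as the ray $x_3$ of the second copy. This one lands
together with $x_4$\,, which continues as the ray $x_5$ of the first copy, and
so on. The class consists of the rays $x_{4i+1}$ and $x_{4i+2}$ of the first
copy, and it is not closed for the same reason as above. \mybox

\begin{rmk}[Scope of the counterexamples]\label{Rscope}
1. Only one of the two polynomials is postcritically infinite by necessity. The
wake $\mathcal{V}$ contains hyperbolic and Misiurewicz parameters, and the same
$c$ works for all of them. The results are new for limbs that are not
conjugate, and they apply to every such pair of limbs.

2. By Theorem~\ref{Tlong}.2, the hypothesis of bounded diameters in Epstein's
criterion fails for generic pairs. It is not claimed that the topological
mating fails generically: the proof of Theorem~\ref{Tinf} needs a special
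choice of the parameter in every step.

3. We have used the standard definition of the topological mating, which
collapses the ray-equivalence classes themselves \cite{ay, jrc}. One may
collapse the classes of the smallest \emph{closed} equivalence relation
containing them instead. Whether this always gives a sphere in non-conjugate
limbs is not decided here.
\end{rmk}

\end{document}
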